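\documentclass[a4paper]{article}
\usepackage[inner=30mm,outer=30mm,textheight=225mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\tri}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\NP}{\mathrm{NP}}

\title{Recognising Link Exteriors is NP-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Almost normal surfaces were introduced to recognise the 3-sphere, and they also
underlie the algorithm that decides whether a 3-manifold embeds in the
3-sphere. The first problem lies in NP. The second is NP-hard, even for
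manifolds bounded by tori, and the known algorithm has a tower of exponentials
for its running time. Here we close this gap for manifolds bounded by tori:
deciding whether such a manifold embeds in the 3-sphere, or equivalently whether
it is a link exterior, is NP-complete. The main step is to show that a link
exterior with $n$ tetrahedra can be filled to the 3-sphere along slopes of
length $2^{\poly(n)}$, regardless of how many components the link has. We then
use normal and almost normal planar surfaces to certify such fillings without
ever building the exponentially large triangulations that they produce.
\end{abstract}

\section{Introduction} \label{s-intro}

The 3-sphere recognition algorithm of Rubinstein \cite{rubinstein} and Thompson
\cite{thompson94} was the first application of almost normal surfaces, and much
work has since gone into making it efficient. On the practical side we have the
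0-efficient triangulations of Jaco and Rubinstein \cite{jr} and the
quadrilateral-octagon coordinates of Burton \cite{burton-qo}. On the theoretical
side, Ivanov \cite{ivanov} and Schleimer \cite{schleimer} placed the problem in
NP. Zentner \cite{zentner} placed it in coNP under the generalised Riemann
hypothesis, and Baldwin and Sivek \cite{baldwin-sivek} have recently removed this
assumption.

Once we allow boundary, the natural question is whether a 3-manifold
\emph{embeds} in $S^3$. Far less is known here:
\begin{itemize}
\item Jaco and Sedgwick \cite{jaco-sedgwick} gave an algorithm for manifolds
bounded by a single torus.
\item Matou\v{s}ek, Sedgwick, Tancer and Wagner \cite{mstw} used almost normal
planar surfaces to prove that the general problem is decidable. The running time
that comes from their proof is a tower of exponentials, and we know of no better
published bound even when every boundary component is a torus.
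\item De Mesmay, Rieck, Sedgwick and Tancer \cite{dmrst} proved that the problem
is NP-hard. Their reduction produces manifolds whose boundary components are all
tori.
\end{itemize}

In this paper we determine the complexity of this last class of instances. By
Fox's re-embedding theorem \cite{fox}, a compact connected 3-manifold bounded by
tori embeds in $S^3$ if and only if some Dehn filling of all its boundary tori
gives $S^3$. We call such a manifold a \emph{link exterior}, and such a filling
an \emph{$S^3$ filling}.

\begin{theorem} \label{t-main}
The following problem lies in $\NP$, and is therefore $\NP$-complete: given a
triangulation of a compact connected 3-manifold $X$ whose boundary is a union of
tori, does $X$ embed in $S^3$?
\end{theorem}

In particular the problem can be solved in singly exponential time and in
polynomial space. Behind Theorem~\ref{t-main} is a purely topological statement.

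\begin{theorem} \label{t-slopes}
There is a polynomial $p$ with the following property. Every link exterior
triangulated with $n$ tetrahedra has an $S^3$ filling in which each slope is
represented by a curve that crosses the edges at most $2^{p(n)}$ times.
\end{theorem}

The theorem cannot apply to every $S^3$ filling, since the Whitehead link
exterior already has infinitely many. An exponential bound is also necessary,
since layering tetrahedra onto the boundary of a knot exterior can make its
meridian exponentially long.

There are two obstacles to overcome:
\begin{itemize}
\item The known approach finds one short slope, fills along it, and starts again.
Each slope is exponential in the size of the current triangulation, and this
size grows with every filling. The bounds therefore compound with the number of
boundary tori, which may be linear in $n$.

We avoid this by discarding the triangulation after each filling and building a
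new one from the hyperbolic geometry. Its size is controlled by volume, which
decreases. Whatever volume cannot see is stored in $2\times2$ gluing matrices,
and we show that these grow only by a polynomial number of bits at each step.

\item A Dehn filling along a slope of exponential length can require
exponentially many tetrahedra in a layered solid torus. We therefore cannot
simply fill and then call on the 3-sphere certificate of Ivanov or Schleimer.

Instead we fill only along the boundary of a normal planar surface, and
immediately crush the resulting sphere or disc. All of the layered tetrahedra
disappear, and their entire effect is to fold each filled torus along one edge.
\end{itemize}

Several ingredients come from earlier work. Induction on short filling slopes is
used in \cite{mstw}, and in combination with torus decompositions by Rieck and
Yamashita \cite{rieck-yamashita}. Our volume estimates follow the method of Agol
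and Dunfield \cite{ast}. Lemma~\ref{l-white} adapts an argument of White
\cite{white} and of Agol and Liu \cite{agol-liu}. The planar surfaces are
supplied by Li \cite{li}, and we shrink them using the functional of Casson that
appears in \cite{jr,burton-qo}. We do not settle the case of boundary components
of higher genus.

Section~\ref{s-normal} collects what we need about normal surfaces, and
Section~\ref{s-hyp} proves the hyperbolic estimates. In Section~\ref{s-blocks} we
introduce block trees, which record the gluing matrices, and in
Section~\ref{s-short} we use them to prove Theorem~\ref{t-slopes}.
Section~\ref{s-cert} describes the certificate and proves Theorem~\ref{t-main}.
We close in Section~\ref{s-higher} with some remarks on higher genus.

\section{Normal and Almost Normal Surfaces} \label{s-normal}

We take the basics of normal and almost normal surface theory for granted; see
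\cite{jr,burton-qo} for background. All 3-manifolds are compact and orientable
unless they are explicitly given a cusped hyperbolic metric, and triangulations
need not be simplicial. We write $\poly(n)$ for any quantity bounded by a
universal polynomial in $n$. The intersection number of two slopes is
$\Delta(\cdot,\cdot)$, and $\|\cdot\|$ is the Euclidean norm on $\Z^2$ or the
associated operator norm. For $A\in GL_2(\Z)$ we have
$\|A^{-1}\|=\|A\|\geq1$.

\begin{definition}[Marked Triangulation]
A \emph{marked triangulation of size $N$} is a triangulation with at most $N$
tetrahedra, together with a basis for the first homology of each boundary torus,
where each basis element is a closed edge path with at most $N$ edges. The
\emph{norm} of a slope is the norm of its coordinate vector in this basis.
\end{definition}

Using spanning trees, any triangulation with $n$ tetrahedra can be marked with
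size $O(n)$. A slope of norm $L$ is represented by a curve that crosses
$\poly(N)L$ edges, and conversely. Filling along slopes of norm $\poly(N)$ gives
a marked triangulation of size $\poly(N)$.

\subsection{Cutting and crushing}

Our first lemma is a standard use of the parallelity bundle; compare
\cite{lackenby}.

\begin{lemma} \label{l-cut}
Let $Y$ have a marked triangulation of size $N$, and let $F$ be a normal surface
with $w$ normal discs that consists of $\poly(N)$ spheres and tori. Cut $Y$ along
$F$ and cap off the spheres. The result has a marked triangulation of size
$\poly(N)$ that keeps the given bases on $\partial Y$, and in which the two bases
on each torus of $F$ differ by a matrix of norm at most $\poly(N)w^2$.
\end{lemma}

\begin{proof}
The surface $F$ cuts each tetrahedron into pieces, of which all but at most six
are products between parallel normal discs. Let $G$ be a thin regular
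neighbourhood of the non-product pieces in the cut manifold. It contains
$\partial Y$ and meets only $\poly(N)$ pieces. We can therefore triangulate it
with $\poly(N)$ tetrahedra, in such a way that $\partial Y$ is subdivided and
each edge on $F$ lies in a normal disc.

The rest of the cut manifold is an $I$-bundle over a compact surface $\Sigma$,
and it meets $G$ in the bundle over $\partial\Sigma$. Its horizontal boundary is
a subsurface of two copies of $F$ with $\poly(N)$ boundary edges. Hence $\Sigma$
can be cut into discs along a graph with $\poly(N)$ edges. Building this graph
from a spanning tree in the cell structure of $\Sigma$, we may assume that each
edge crosses at most $\poly(N)w$ cells. This divides the bundle into $\poly(N)$
balls, which we triangulate by coning. We cap off the spheres by coning also.

Each new boundary torus is cut into discs by the edges of $G$ and the lifts of
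this graph, and we choose its basis from simple cycles in these edges. Each basis
curve crosses at most $\poly(N)w$ normal discs of $F$, so any two of them have
intersection number at most $\poly(N)w^2$.
\end{proof}

Next we recall the \emph{crushing} operation. Let $S$ be a normal sphere or disc
that is not a vertex link, and so contains a quadrilateral. Suppose that a
tetrahedron contains a quadrilateral of $S$ that misses the opposite edges $e$
and $e'$. We identify the two faces that contain $e$ by the map that fixes $e$,
and we do the same for $e'$. We then delete all such tetrahedra, and reglue the
surviving faces by following the resulting chains of identifications. This takes
polynomial time, and depends only on which quadrilateral types occur in $S$.

\begin{theorem}[Jaco and Rubinstein \cite{jr}; see also \cite{burton-crush}]
\label{t-crush}
Crushing a non-vertex-linking normal sphere or disc in a triangulation of $X$
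gives a triangulation of a manifold $X'$, which is obtained from $X$ by a
sequence of the following operations: undoing a connected sum, cutting along a
properly embedded disc, capping a boundary sphere with a ball, and deleting a
component that is $B^3$, $S^3$, $\R P^3$, $L(3,1)$ or $S^2\times S^1$.
\end{theorem}

\begin{definition}[Homology Test]
A 3-manifold \emph{passes the homology test} if its boundary consists of spheres
and tori, and the first homology of each component is free abelian with rank
equal to the number of boundary tori of that component. A disconnected manifold
\emph{embeds} if each of its components embeds in $S^3$.
\end{definition}

By Alexander duality, a manifold bounded by spheres and tori that embeds will
pass the test.

\begin{lemma} \label{l-crush}
In Theorem~\ref{t-crush}, suppose that $X$ passes the homology test. Then so does
$X'$, it has no more boundary tori than $X$, and $X'$ embeds if and only if $X$
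embeds.
\end{lemma}

\begin{proof}
The first Betti number of any 3-manifold is at least its number of boundary tori.
It follows that a connected sum passes the test if and only if both summands do.
A connected sum also embeds if and only if both summands do, by the Sch\"onflies
theorem. In particular, $X$ has no summand $\R P^3$, $L(3,1)$ or $S^2\times S^1$.

Capping a boundary sphere removes a ball summand. Cutting along a disc that is
essential on a boundary torus replaces a solid torus summand by a ball summand.
Any other disc has trivial boundary, and it separates because there is no
$S^2\times S^1$ summand. Cutting along it undoes a connected sum and adds a ball
summand. Each operation therefore has the required properties.
\end{proof}

\subsection{Planar surfaces}

A connected triangulation with non-empty boundary is \emph{0-efficient} if every
normal disc in it is a vertex link. Suppose that it also has a torus boundary
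component. Then it contains no normal spheres, the manifold is irreducible with
incompressible boundary, and each boundary component has exactly one vertex
\cite[Proposition~5.15]{jr}. Each boundary torus then consists of two triangles.

On a two-triangle torus every slope has a unique normal representative, which
meets the three edges $q$, $p$ and $p+q$ times for some coprime $p\geq q\geq0$.
The only other connected normal curve is the vertex link \cite{jaco-sedgwick}.

The following theorem combines a result of Li \cite{li}, which extends the thin
position argument of Thompson \cite{thompson97}, with the almost normal form of
Bachman, Derby-Talbot and Sedgwick \cite{bds}. The same combination is used in
\cite{mstw}.

\begin{theorem} \label{t-planar}
Let $X$ be the exterior of a non-empty link in $S^3$, and suppose that $X$ is
irreducible with incompressible boundary. Then every triangulation of $X$
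contains a connected planar surface $P$, whose boundary is non-empty and consists
of essential curves, such that either:
\begin{itemize}
\item $P$ is normal, and all but at most one of its boundary curves are
meridians; or
\item $P$ is almost normal, and all of its boundary curves are meridians.
\end{itemize}
\end{theorem}

If the exceptional piece of $P$ is a tube then we can compress it and keep a
component with non-empty boundary. We may therefore assume that $P$ is normal or
that its exceptional piece is an octagon.

Finally we recall the usual bound on fundamental solutions \cite{hlp,schrijver}.
Consider a homogeneous system of $\poly(n)$ linear equations in $\poly(n)$
variables, with integer coefficients of size $2^{\poly(n)}$. Every non-negative
integer solution is a sum of \emph{fundamental} solutions, which are those that
cannot be decomposed further, and the fundamental solutions have entries of size
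$2^{\poly(n)}$.

\section{Hyperbolic Estimates} \label{s-hyp}

For a 3-manifold $Y$ bounded by tori, let $\vol(Y)$ be the total volume of the
hyperbolic pieces in its geometric decomposition. This is proportional to the
simplicial volume. It is $O(N)$ if $Y$ has a triangulation with $N$ tetrahedra,
and it does not increase under Dehn filling \cite[Chapter~6]{thurston}.

Let $H$ be a cusped hyperbolic manifold of finite volume. On each cusp we use the
\emph{standard horotorus}, whose shortest loop has length one. The cusps that
these tori bound have disjoint embedded interiors. A standard horotorus has area
$A\geq\sqrt3/2$, and its cusp has volume $A/2$. The \emph{length} of a slope is
measured on this torus. We give each cusp a \emph{reduced basis}, consisting of
two shortest independent loops. These loops have length $O(\vol(H))$, and a slope
of length $L$ has norm $O(L)$.

\begin{definition}[Short Slope]
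A slope on a cusp of $H$ is \emph{short} if its length is at most $20$, and is
\emph{long} otherwise.
\end{definition}

The number of short slopes on a cusp is bounded by a universal constant. We use
two standard facts about such manifolds $H$:
\begin{itemize}
\item \emph{The $2\pi$ theorem} \cite{bleiler-hodgson,fkp}. There is a universal
$\kappa>0$ such that any filling of $H$ along long slopes has a complete metric
with sectional curvature at most $-\kappa$. This metric agrees with the
hyperbolic metric down to depth one below the standard horotori, where the slopes
still have length greater than $20/e>7$.

\item \emph{Thick triangulations} \cite[\S5.11]{thurston}, \cite{bowditch}.
Suppose that $\vol(H)\leq V$ and that every closed geodesic has length at least
$\varepsilon$, where $\varepsilon\leq1$. Cut off the cusps at depth one and
rescale by $1/\varepsilon$. The result has uniformly bounded geometry, and so has
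a uniformly bi-Lipschitz triangulation. Together with the reduced bases, this is
a marked triangulation of size $\poly(V/\varepsilon)$.
\end{itemize}

\subsection{Filling and drilling}

We need to know that a short filling loses a definite amount of volume, and that
drilling a very short geodesic gains almost none. Both follow from the next
theorem. In the smooth case it is due to Perelman; see
\cite[\S93]{kleiner-lott} and \cite{ast}. The case with corners follows by
smoothing \cite{bar-hanke}, at an arbitrarily small cost in scalar curvature and
volume. Our sign convention gives a round ball positive mean curvature.

\begin{theorem} \label{t-scalar}
Let $M$ be a closed 3-manifold, obtained by isometrically gluing smooth
Riemannian manifolds along their boundaries. Suppose that each has scalar
curvature at least $-6\lambda^2$, where $\lambda>0$, and that along each gluing
surface the two mean curvatures have non-negative sum. Then $\vol(M)$ is at most
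$\lambda^3$ times the total Riemannian volume.
\end{theorem}

A flat torus of area $A$, together with a slope of length $2\pi\sinh R$, bounds a
hyperbolic tube of radius $R$ with this slope as meridian. The tube has volume
$\frac{A}{2}\tanh R$ and boundary mean curvature $2\coth 2R$. A cusp with the
same boundary has volume $\frac{A}{2}$ and boundary mean curvature $2$. Replacing
a cusp by a tube therefore reduces volume, and creates a corner of the sign that
Theorem~\ref{t-scalar} requires.

This lets us apply Theorem~\ref{t-scalar} to a manifold $Y$ whose ends are
hyperbolic cusps, possibly rescaled. We replace these cusps by tubes, choosing
slopes that tend to infinity and meet any Seifert fibres at least twice. By
hyperbolic Dehn filling, the values of $\vol$ for the resulting closed manifolds
tend to $\vol(Y)$.

\begin{lemma} \label{l-drop}
Let $\delta=1/100$. If $s$ is a short slope on a cusp of $H$, then
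$\vol(H(s))\leq\vol(H)-\delta$.
\end{lemma}

\begin{proof}
Replace the standard cusp by a tube with meridian $s$. Its radius satisfies
$\sinh R\leq10/\pi$, so the volume falls by at least
$\frac{\sqrt3}{4}(1-\tanh R)>\delta$. Now apply Theorem~\ref{t-scalar} with
$\lambda=1$.
\end{proof}

\begin{lemma} \label{l-drill}
There are universal constants $\ell_0,C>0$ with the following property. Let
$\gamma$ be a shortest closed geodesic in a finite-volume hyperbolic manifold
$G$, and suppose that its length $\ell$ is less than $\ell_0$. Then $G-\gamma$ is
hyperbolic, and $\vol(G-\gamma)\leq(1+C\sqrt\ell)\vol(G)$.
\end{lemma}

\begin{proof}
This is the estimate of Agol and Dunfield \cite{ast}. The complement of a simple
geodesic is hyperbolic \cite{kojima}. Define $R$ by $e^{2R}=\ell^{-1/2}$. If
$\ell_0$ is small then the tube of radius $R$ about $\gamma$ is embedded
\cite{meyerhoff}, and its boundary has area $\pi\ell\sinh2R=O(\sqrt\ell)$.

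Replace this tube by a cusp of constant curvature $-\lambda^2$, where
$\lambda=\coth2R=1+O(\ell)$. The mean curvatures match, and the new cusp has
volume $O(\sqrt\ell)$. The result follows from Theorem~\ref{t-scalar}, since
$\vol(G)$ is bounded away from zero.
\end{proof}

\subsection{Triangulations and long slopes}

The next lemma lets us pass from an arbitrary triangulation to the geometry.

\begin{lemma} \label{l-white}
Let $M$ be obtained by filling every cusp of $H$ along a long slope. If $M$ has a
triangulation with $N$ tetrahedra, then each of these slopes has length at most
$2^{O(N)}$.
\end{lemma}

\begin{proof}
After subdividing twice we may assume that the triangulation is simplicial. Let
$K$ be its 2-skeleton, which has $2N$ triangles. Give $M$ the metric of the
$2\pi$ theorem. Choose a map $f:M\to M$, homotopic to the identity, that sends
the vertices outside the cusp regions, each edge to a geodesic, and each triangle
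to a geodesic cone. Each triangle has area at most $\pi/\kappa$ under $f$.

Fix a filling slope $a$. The horotori at depths between $0$ and $1$ bound solid
tori with meridian $a$. By Sard's theorem and the coarea formula, one of these
solid tori $U$ has $\partial U$ transverse to $f$ on each simplex, with $f|_K$
meeting $\partial U$ in curves of total length $O(N)$. Since $\partial U$ is
convex, $U$ is $\pi_1$-injective and its lifts to the universal cover are convex.
Put
\[ W=f^{-1}(U),\qquad W_\partial=f^{-1}(\partial U),\qquad
   K_U=K\cap W,\qquad K_\partial=K\cap W_\partial . \]

We first show that $f_*:H_2(K_U,K_\partial;\Q)\to H_2(U,\partial U;\Q)$ is
non-zero. Let $u\in H^2(U,\partial U;\Q)$ and $\theta\in H^1(U;\Q)$ be
generators. Since $f$ has degree one, $f^*u\smile f^*\theta\neq0$. If $f_*$ were
zero, then $f^*u$ would be the image of a class
$u'\in H^2(W,W_\partial\cup K_U;\Q)$. The cohomology of this pair is a direct sum
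over the tetrahedra $\sigma$. Every loop in $W\cap\sigma$ maps to a loop that is
trivial in $M$, and hence in $U$, so $f^*\theta$ vanishes on each $W\cap\sigma$.
Therefore $u'\smile f^*\theta=0$, a contradiction.

Next we find a small cycle on which $f_*$ is non-zero. The group
$H_2(K_U,K_\partial;\Q)$ is the kernel of an incidence matrix with entries $0$
and $\pm1$. Its columns are the components in which $W$ meets the triangles, and
its rows are the intervals in which $W$ meets the edges. By convexity, each
component meets each side of its triangle in at most one interval. In each
triangle, at most one component can meet all three sides. Thus at most $2N$
columns have three non-zero entries, and the others have at most two.

The kernel is spanned by vectors of minimal support, so we can choose such a
vector $z$ with $f_*z\neq0$. Suppose that its support consists of $m$ columns.
Restricted to these columns, some $m-1$ independent rows determine $z$ up to
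scale. If the $j$th of these rows has $e_j$ non-zero entries, then $e_j\geq2$ and
\[ \sum_j(e_j-2)\leq(2m+2N)-2(m-1)=2N+2. \]
A row with two entries says that two coordinates of $z$ agree up to sign. We use
these rows to eliminate variables, which does not increase the $\ell^1$ norm of
any other row. By Cramer's rule we can then scale $z$ to an integer vector whose
entries are bounded by
\[ \prod_{e_j\geq3}e_j\ \leq\ \prod_j3^{e_j-2}\ \leq\ 3^{2N+2}. \]

Finally, $f(\partial z)$ is an integer 1-cycle on $\partial U$ that represents a
non-zero multiple of $a$. Its length is at most $3^{2N+2}\cdot O(N)$, and the
lemma follows.
\end{proof}

\section{Block Trees} \label{s-blocks}

We now describe link exteriors in a way that separates the hyperbolic geometry
from the gluing data.

\begin{definition}[Block Tree]
A \emph{block tree} is a finite tree in which each vertex is one of the
following:
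\begin{itemize}
\item a \emph{hyperbolic block}, which is a hyperbolic link exterior with a
reduced basis on each cusp;
\item a \emph{pants block}, which is the product of a pair of pants with a
circle, with the basis $(f,\sigma)$ on each boundary torus given by the fibre and
the boundary of a section;
\item a \emph{solid torus}, with a basis consisting of a meridian and a
longitude;
\item a \emph{free end}, which is a leaf labelled by a torus with a basis.
\end{itemize}
The edges at a vertex correspond to its tori, and each edge $e$ carries a gluing
matrix $A_e\in GL_2(\Z)$. Gluing gives a 3-manifold whose boundary tori are the
free ends.

A \emph{block forest} is a disjoint union of block trees. Its \emph{size} is the
number of vertices plus $\sum_e\log_2\|A_e\|$. A \emph{solution} is a choice of
slope at every free end that turns each tree into $S^3$. The norms of these
slopes are measured in the bases of the free ends.
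\end{definition}

A forest \emph{represents} a marked manifold $Y$ if $Y$ is a connected sum of the
manifolds given by its trees, and the free ends carry the bases of $\partial Y$.
Its solutions are then exactly the $S^3$ fillings of $Y$.

\begin{theorem} \label{t-decompose}
There is a universal $c>0$ with the following property. Let $V\geq1$ and
$\varepsilon=cV^{-4}$. Let $Y$ be a link exterior with non-empty boundary, with
$\vol(Y)\leq V$, and with a marked triangulation of size $N$. Then $Y$ is
represented by a block forest of size $\poly(N)$. The hyperbolic blocks have no
closed geodesics shorter than $\varepsilon$, and their total volume is at most
$\vol(Y)+\delta/2$.
\end{theorem}

\begin{proof}
By Kneser's theorem, the prime decomposition of $Y$ is realised by $O(N)$ normal
spheres. We apply Lemma~\ref{l-cut} and discard any $S^3$ components. Each
remaining summand is an irreducible link exterior with a marked triangulation of
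size $\poly(N)$.

In each summand with incompressible boundary, the JSJ tori number $\poly(N)$, and
they can be realised as a normal surface with $2^{\poly(N)}$ discs
\cite{mijatovic}. They are separating, since $Y$ lies in $S^3$. Applying
Lemma~\ref{l-cut} again, we obtain trees of Seifert fibred and hyperbolic pieces.
Each piece has a marked triangulation of size $\poly(N)$, and the gluing matrices
have norm $2^{\poly(N)}$. It remains to represent each piece by a block tree of
size $\poly(N)$, after which we join these trees by multiplying matrices.

\medskip
\emph{Seifert fibred pieces.} For a solid torus, the meridian spans the kernel of
the map on first homology. For $T^2\times I$, the identification between the two
ends can also be read from homology. In both cases Cramer's rule gives a single
edge whose matrix has norm $2^{\poly(N)}$.

Any other Seifert fibred piece has a planar base, since $S^3$ contains no Klein
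bottles or non-separating tori. By a theorem of Jackson \cite{jackson}, it is cut
into solid tori by normal vertical annuli of total weight $2^{\poly(N)}$. These
annuli meet every boundary torus, so the fibre $f$ has norm $2^{\poly(N)}$ on
each. On the $i$th boundary torus, choose a slope $h_i$ of norm $2^{\poly(N)}$
with $\Delta(h_i,f)=1$.

Take a section over the complement of the exceptional fibres. We can choose it so
that the exceptional fibres have invariants $\beta_j/\alpha_j\in(0,1)$, and so
that its boundary slopes are $h_1+tf,h_2,h_3,\ldots$ for some integer $t$. By
Hadamard's inequality, any filling of the piece along slopes of norm
$2^{\poly(N)}$ has homological torsion of order $2^{\poly(N)}$. Filling along the
fibres gives torsion of order $\prod\alpha_j$. Filling along the $h_i$ gives
first homology of order $\prod\alpha_j\cdot|t\pm\sum\beta_j/\alpha_j|$, unless
this number is zero. Hence there are $\poly(N)$ exceptional fibres, and $|t|$ and
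all the $\alpha_j$ are at most $2^{\poly(N)}$. A pants decomposition of the base
now gives the required block tree.

\medskip
\emph{Hyperbolic pieces.} While some hyperbolic piece has a closed geodesic
shorter than $\varepsilon$, we drill out its shortest geodesic. As long as the
total volume is at most $2V$, there are $O(V)$ cusps, and by Lemma~\ref{l-drill}
each drilling adds $O(V\sqrt\varepsilon)$ to the volume. Each drilling also adds
a cusp. If $c$ is small, the process therefore stops with a total increase of at
most $\delta/2$.

Each hyperbolic piece $G$ is now a filling $H(a_1,\ldots,a_m)$ of some of the
cusps of a hyperbolic block $H$, where $m=O(N)$. Every $a_i$ is long, since
otherwise Lemma~\ref{l-drop} would give
\[ \vol(G)\leq\vol(H(a_i))\leq\vol(H)-\delta\leq\vol(G)-\delta/2. \]

On each boundary torus of $G$, consider the slopes $(1,j)$ in the marked basis.
Only boundedly many of these are short in $H$, so there are two long ones with
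$|j|$ bounded. Fill every boundary torus of $G$ along the first of these, and
separately along the second. Both results have triangulations with $\poly(N)$
tetrahedra. By Lemma~\ref{l-white}, the $a_i$ and both of our chosen slopes have
length $2^{\poly(N)}$ in $H$. The same is then true of the marked basis curves.
We can therefore represent $G$ by the block $H$, together with $m$ solid tori and
its free ends, using matrices of norm $2^{\poly(N)}$.
\end{proof}

\section{Short Fillings} \label{s-short}

We prove Theorem~\ref{t-slopes} in two stages. First we treat forests without
hyperbolic blocks, and then we reduce the general case to this one.

\subsection{Graph manifolds}

\begin{theorem} \label{t-graph}
Suppose that a block forest of size $s$ has no hyperbolic blocks, and that it has
a solution. Then it has a solution in which every slope has norm $2^{O(s)}$.
\end{theorem}

\begin{proof}
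For a large universal constant $k$, put
\[ \Phi=k\cdot(\mbox{number of pants blocks})+\sum_e\log_2\|A_e\| . \]
We describe reductions that each remove a pants block and do not increase $\Phi$.
A reduction may fix the slope at one free end, and this slope will have norm
$2^{O(\Phi)}$. The new forest will have a solution, and each of its solutions
will extend to a solution of the old forest. When no pants blocks remain, each
tree is a single edge $e$, for which we can choose slopes of norm at most
$\|A_e\|$. The theorem then follows.

Take a tree that contains a pants block, and fix a solution. Each leaf now has a
meridian. We write $\alpha$ for the intersection number of this meridian with the
fibre of the adjacent pants block. A \emph{region} is a maximal connected union
of pants blocks whose fibres agree. We apply the first of the following
reductions that is available.
\begin{enumerate}[(i)]
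\item \emph{Some leaf has $\alpha=0$.} If it is a free end, we fix its slope to
be the fibre. The filled pants block is a connected sum of two solid tori whose
meridians are fibres. We replace it with these two solid tori, which splits the
tree in two.

\item \emph{Some solid torus has $\alpha=1$.} Its meridian is $\sigma+tf$ with
$|t|\leq\|A_e\|$, where $e$ is its edge. The filled pants block is
$T^2\times I$, and its two bases differ by a matrix of norm at most
$|t|+1\leq2\|A_e\|$. We delete the block and merge its other two edges.

\item \emph{Some region has two free ends, one of which has $\alpha=1$.} By
twisting along a vertical annulus between them, we can change the solution so
that this end has slope $\sigma$. We fix this slope and proceed as in (ii).
\end{enumerate}

Suppose now that none of these applies. Call a pants block \emph{thin} if it is a
region by itself and has a free end with $\alpha=1$. By (iii), its other two
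neighbours are solid tori or pants blocks. Every other region has at least three
boundary tori that lead either to other regions or to leaves with $\alpha\geq2$.
Indeed, a region with a leaf that has $\alpha=1$ has exactly one such leaf, so if
it has at most two other boundary tori then it is a thin block.

In our solution each thin block becomes $T^2\times I$. Consider a maximal chain
of $r\geq1$ thin blocks, and identify all of the tori along it. Let
$f_1,\ldots,f_r$ be the fibres of these blocks. Let $f_0$ and $f_{r+1}$ be the
fibres or meridians of the vertices at the two ends of the chain. Put
$d_i=\Delta(f_i,f_{i+1})\geq1$.

We claim that some thin block, in some chain, satisfies
\begin{equation} \label{e-critical}
\Delta(f_{i-1},f_{i+1})<d_{i-1}+d_i .
\end{equation}
Suppose not, and put $x_i=\Delta(f_0,f_i)$. The linear relation among three
vectors in the plane gives
\[ \Delta(f_{i-1},f_{i+1})\,x_i\leq d_ix_{i-1}+d_{i-1}x_{i+1}, \]
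and therefore $d_{i-1}(x_{i+1}-x_i)\geq d_i(x_i-x_{i-1})$. Since $x_0=0$ and
$x_1\geq1$, the $x_i$ are strictly increasing. Thus $\Delta(f_0,f_{r+1})\geq2$
for every chain.

If every region is thin, the filled manifold then has non-trivial first homology.
Otherwise, each chain that ends in a solid torus contributes an exceptional fibre
to the region at its other end. Each region that is not thin becomes a Seifert
fibred space in which the boundary tori and exceptional fibres number at least
three in total. The filled manifold then either contains an incompressible torus,
or is Seifert fibred with at least three exceptional fibres. In no case is it
$S^3$, which proves the claim.

Our final reduction uses this block.
\begin{enumerate}[(i)]
\setcounter{enumi}{3}
\item \emph{Some thin block satisfies (\ref{e-critical}).} We fix the slope
$\sigma+tf$ that our solution gives to its free end, delete the block, and merge
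its other two edges.
\end{enumerate}
Let $A_1$ and $A_2$ be the matrices on these two edges. Let $(u_1,v_1)$ and
$(u_2,v_2)$ be the bases of the two neighbours, so that $u_1=f_{i-1}$ and
$u_2=f_{i+1}$. Use coordinates $(x,y)$ on the torus in which $f_i=(0,1)$. The
$x$-coordinates of $u_j$ and $v_j$ are at most $\|A_j\|$ in absolute value, and
that of $u_j$ is non-zero.

By (\ref{e-critical}), the ratios $y/x$ for $u_1$ and $u_2$ differ by less than
$1/d_{i-1}+1/d_i\leq2$. Before the twist by $t$, these ratios are bounded by
$\|A_1\|$ and $\|A_2\|$. Hence $|t|\leq\|A_1\|+\|A_2\|+2$, and the slope that we
have fixed has norm $2^{O(\Phi)}$.

After an integer shear we may assume that $|y|\leq3|x|$ for both $u_1$ and $u_2$.
Since $\det(u_j,v_j)=\pm1$, it follows that $|y|\leq3|x|+1$ for $v_j$. All
coordinates of the $j$th basis are now $O(\|A_j\|)$. The merged matrix therefore
has norm $O(\|A_1\|\,\|A_2\|)$, and $\Phi$ does not increase if $k$ is large
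enough.
\end{proof}

\subsection{Removing hyperbolic blocks}

\begin{proof}[Proof of Theorem~\ref{t-slopes}]
Let $X$ be a link exterior with $n$ tetrahedra and non-empty boundary, marked
with size $O(n)$. Put $V=\vol(X)+1=O(n)$ and $\varepsilon=cV^{-4}$. These values
stay fixed throughout the proof. By Theorem~\ref{t-decompose}, $X$ is represented
by a forest of size $\poly(n)$. We modify this forest in steps, maintaining the
following properties:
\begin{itemize}
\item its free ends are the marked boundary tori of $X$;
\item it has a solution, and each of its solutions is an $S^3$ filling of $X$;
\item its hyperbolic blocks have total volume at most $V$, and have no closed
geodesics shorter than $\varepsilon$.
\end{itemize}

Fix a solution, and let $H$ be a hyperbolic block. The tree containing $H$ fills
to $S^3$, and each complementary region of $H$ in this $S^3$ is either a solid
torus or the exterior of a non-trivial knot.

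At least one of these regions is a solid torus whose meridian $s$ is short in
$H$. If not, then by the $2\pi$ theorem the union of $H$ with all of the solid
tori would be negatively curved. It would either be closed, or have
incompressible boundary along which we attach knot exteriors. Either way, $S^3$
would have infinite fundamental group.

Let $e$ be the edge that leads to this solid torus, and let $Z$ be the subtree
beyond $e$. We split our tree at $e$ and treat the two sides separately.
\begin{itemize}
\item To $Z$ we attach a trefoil exterior, matching its meridian with $s$. The
trefoil exterior consists of one pants block and two solid tori, and $s$ has
bounded norm, so this adds $O(1)$ to the size.

Every torus in $S^3$ bounds a solid torus, and the trefoil exterior has only one
$S^3$ filling. A choice of slopes therefore solves this new tree if and only if
it turns $Z$ into a solid torus with meridian $s$.

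\item On the other side we replace $H$ by $H(s)$, which is a link exterior
because it lies in $S^3$. If $H(s)$ is closed then it is $S^3$, and we discard
it.

Otherwise, the thick triangulation of $H$ has size
$\poly(V/\varepsilon)=\poly(n)$. Since $s$ is short, $H(s)$ also has a marked
triangulation of size $\poly(n)$, with the same bases on the remaining cusps. We
replace $H(s)$ by the forest that Theorem~\ref{t-decompose} provides, and join
its free ends to the old neighbours of $H$ by multiplying matrices.
\end{itemize}

Our solution still solves the new forest. Conversely, a solution of the new
forest turns $Z$ into a solid torus with meridian $s$. It then turns the old tree
into a connected sum of copies of $S^3$, and so it solves the old forest.

The size has grown by at most $\poly(n)$. Here it is essential that the thick
triangulation depends only on $V$ and $\varepsilon$, and not on the matrices that
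have accumulated so far. By Lemma~\ref{l-drop}, the new hyperbolic blocks that
replace $H$ have total volume at most
\[ \vol(H(s))+\delta/2\leq\vol(H)-\delta/2 . \]
After at most $2V/\delta=O(n)$ steps we therefore reach a forest of size
$\poly(n)$ with no hyperbolic blocks. Theorem~\ref{t-graph} gives a solution
whose slopes have norm $2^{\poly(n)}$, as required.
\end{proof}

\section{The Certificate} \label{s-cert}

Our certificate is a sequence of moves, each of which fills some boundary tori
and crushes a sphere or disc. We first show that such a move can be carried out
quickly, and then that a suitable move is always available.

\subsection{Filling and crushing}

\begin{definition}[Filling Surface]
Let $\tri$ be a triangulation of $X$, and let $I$ be a possibly empty set of
boundary tori that each consist of two triangles. Let $F$ be a connected normal
surface, not a vertex link, that meets each torus $i\in I$ in $b_i\geq1$ copies
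of an essential curve $\mu_i$ and in nothing else. Write $X(\mu)$ for the filling
of $X$ along these slopes, and $\widehat F\subset X(\mu)$ for $F$ capped off with
meridian discs. We call $(F,I)$ a \emph{filling surface} if $\widehat F$ is a
sphere or a disc.
\end{definition}

Given the normal coordinates of $F$ in binary, we can test this condition in
polynomial time. The $b_i$ and $\mu_i$ are found by computing greatest common
divisors, the Euler characteristic is linear, and connectedness is tested by the
algorithm of Agol, Hass and Thurston \cite{aht}.

\begin{lemma} \label{l-fold}
Let $(F,I)$ be a filling surface in a triangulation $\tri$ with $n$ tetrahedra.
There is a triangulation $\tri^+$ of $X(\mu)$ in which $\widehat F$ is normal and
is not a vertex link, with the following property. The triangulation $\tri'$
obtained by crushing $\widehat F$ has at most $n+|I|-1$ tetrahedra, and it can be
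computed in polynomial time from $\tri$ and the binary coordinates of $F$.
\end{lemma}

\begin{proof}
We fill each torus $i\in I$ by the usual layering construction
\cite{jaco-sedgwick}. Suppose that $\mu_i$ meets the three edges with weights
$(q,p,p+q)$, where $p\geq q$. If these weights are $(0,1,1)$, we first layer one
tetrahedron over the edge of weight zero, which changes them to $(1,1,2)$. We
regard this tetrahedron as part of $\tri$, and it accounts for the term $|I|$.

While $p>q\geq1$, we layer a tetrahedron over the heaviest edge, which changes
the weights to $(q,p,p-q)$. When we reach $(1,1,2)$, we \emph{fold} the two
boundary triangles together by the map that fixes the heaviest edge. The result
is the Dehn filling along $\mu_i$. The surface $F$ extends normally through the
layers by annuli, and the fold closes up each of its boundary curves. This gives
$\tri^+$ and $\widehat F$. Since $F$ is not a vertex link, it contains a
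quadrilateral, and so does $\widehat F$.

Consider a layered tetrahedron $\mathit{ABCD}$. Let its old faces be
$\mathit{ABC}$ and $\mathit{ACD}$, which share the edge $\mathit{AC}$ of weight
$p+q$. Its new edge $\mathit{BD}$ has weight $p-q$. The directed edges
$\mathit{AB}$ and $\mathit{DC}$ are identified and have weight $p$, and the edges
$\mathit{AD}$ and $\mathit{BC}$ have weight $q$.

For each copy of $\mu_i$, the surface contains $q$ triangles at $A$, $q$
triangles at $C$, and $p-q>0$ quadrilaterals that miss $\mathit{AD}$ and
$\mathit{BC}$. Crushing therefore deletes this tetrahedron, and makes the
identifications
\[ \mathit{ACD}\mapsto\mathit{ABD},\qquad \mathit{ABC}\mapsto\mathit{DBC}. \]
These send the directed edge $\mathit{AC}$ to $\mathit{AB}$ and to $\mathit{DC}$.
Both of these represent the heaviest edge of the new boundary torus, with the
same direction.

By induction, the chain of identifications through all of the layers and the
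final fold joins the two original boundary triangles by the map that fixes their
heaviest edge. We can therefore compute $\tri'$ without building $\tri^+$. We
fold each torus $i\in I$ along the edge that $\mu_i$ meets most often, and then
apply the combinatorial crushing rule to the tetrahedra of $\tri$ that contain
quadrilaterals of $F$. There is at least one such tetrahedron.
\end{proof}

Octagons can be handled by a small subdivision.

\begin{lemma} \label{l-octagon}
An octagonal almost normal surface becomes normal after we subdivide the
tetrahedron that contains the octagon into eight tetrahedra, leaving its faces
unchanged.
\end{lemma}

\begin{proof}
Label the tetrahedron $\mathit{ABCD}$ so that the octagon meets $\mathit{AB}$ and
$\mathit{CD}$ twice each. Add interior vertices $U$ and $V$. Use the tetrahedra
$\mathit{ABCU}$, $\mathit{ABDU}$, $\mathit{ACDV}$ and $\mathit{BCDV}$, together
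with the four tetrahedra that join the edge $\mathit{UV}$ to $\mathit{AC}$,
$\mathit{CB}$, $\mathit{BD}$ and $\mathit{DA}$.

The octagon is the union of triangles at $A$ and $B$ in the first two tetrahedra,
triangles at $C$ and $D$ in the next two, and one quadrilateral in each of the
last four that separates $\{A,B,V\}$ from $\{C,D,U\}$. The other discs in
$\mathit{ABCD}$ are triangles, and these become unions of triangles.
\end{proof}

\subsection{Finding small surfaces}

\begin{lemma} \label{l-exists}
Let $\tri$ be a connected triangulation with $n$ tetrahedra of a manifold $X$
that embeds in $S^3$. Suppose that $\partial X$ consists of spheres and tori, and
includes at least one torus. Then one of the following holds:
\begin{enumerate}[(i)]
\item $\tri$ contains a filling surface with $I=\emptyset$ and with coordinates
at most $2^{\poly(n)}$;
\item after at most one subdivision as in Lemma~\ref{l-octagon}, $\tri$ contains
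a filling surface with $I\neq\emptyset$ and with coordinates at most
$2^{\poly(n)}$, for which $X(\mu)$ embeds in $S^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\tri$ contains a normal disc $D$ that is not a vertex link.
Then $D$ misses some triangle type at every vertex. Some fundamental summand of
$D$ has positive Euler characteristic, and it is not a vertex link. Since $S^3$
contains no projective planes, this summand is a sphere or a disc, and we have
case (i).

Otherwise $\tri$ is 0-efficient, so $X$ is an irreducible link exterior with
incompressible boundary. By Theorem~\ref{t-slopes}, it has an $S^3$ filling whose
slopes $\mu_i$ have normal coordinates at most $2^{\poly(n)}$. Let $P$ be the
planar surface that Theorem~\ref{t-planar} provides for this filling, and let $J$
be the set of tori on which $P$ has meridional boundary curves. A non-meridional
boundary curve, if there is one, lies on a torus outside $J$.

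Take the standard almost normal matching equations \cite{burton-qo}, restricted
to the disc types that occur in $P$. For each $i\in J$, add a variable $b_i$, and
add equations stating that the normal arcs on torus $i$ form $b_i$ copies of
$\mu_i$. All coefficients have size $2^{\poly(n)}$. On the solutions we consider
the linear function
\[ g=\chi+\sum_{i\in J}b_i-O, \]
where $O$ counts octagons. The first two terms give the Euler characteristic of
the capped surface. Since $P$ caps off to a sphere, or to a disc with no octagon,
we have $g(P)>0$.

Write $P$ as a sum of fundamental solutions. One of these, say $F$, has $g(F)>0$.
It has coordinates at most $2^{\poly(n)}$ and at most one octagon. It is
connected, since each of its components is again a solution. It has no
vertex-linking boundary curves, since $P$ misses some type of normal arc on every
torus. The capped surface $\widehat F$ lies in $S^3$ and has positive Euler
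characteristic, so it is a sphere or a disc.

Let $I=\{i\in J\,|\,b_i(F)>0\}$, and suppose that $I$ is empty. Then $F$ is a
normal sphere, a normal disc with essential boundary, or an octagonal almost
normal sphere. The first two are ruled out by 0-efficiency. An octagonal almost
normal sphere normalises on each side, sweeping out a ball or a punctured ball
whose remaining boundary consists of normal spheres \cite{jr,schleimer}. Since
$\tri$ has no normal spheres, both sides would be balls. This is impossible
because $X$ has boundary.

Hence $I\neq\emptyset$. The partial filling $X(\mu)$ lies in $S^3$, and after
applying Lemma~\ref{l-octagon} if necessary we have case (ii).
\end{proof}

\subsection{Verification}

\begin{algorithm}[Verifying an Embedding] \label{a-verify}
The input is a triangulation of a manifold bounded by tori, together with a
certificate. We reject if the manifold is not orientable, or if any of the
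following checks fails.
\begin{enumerate}
\item The certificate lists a sequence of moves. For each move in turn:
\begin{enumerate}[(i)]
\item Subdivide one tetrahedron as in Lemma~\ref{l-octagon}, if the certificate
says to do so.
\item Read a pair $(F,I)$, and check that it is a filling surface.
\item Check that $X(\mu)$ passes the homology test, where $X$ is the current
manifold.
\item Replace the triangulation by the triangulation $\tri'$ of
Lemma~\ref{l-fold}.
\end{enumerate}
\item Check that every remaining boundary component is a sphere, and cone these
spheres off.
\item For each component of the result, verify a 3-sphere certificate of Ivanov
\cite{ivanov} or Schleimer \cite{schleimer}. Then accept.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Algorithm~\ref{a-verify} runs in time polynomial in the length of the input and
the certificate. In particular, $H_1(X(\mu))$ is the quotient of $H_1(X)$ by the
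classes $\mu_i$, and can be computed using Smith normal form.

Suppose that the algorithm accepts. The final manifold embeds, and we work
backwards through the moves. If the result of a move embeds, then $X(\mu)$ embeds
by Lemma~\ref{l-crush}, and so does its submanifold $X$. Hence the input embeds
in $S^3$.

Conversely, suppose that the input embeds. Let it have $n$ tetrahedra and
$k\leq2n$ boundary tori. While some component has a boundary torus, we apply
Lemma~\ref{l-exists} to that component. The resulting move passes every check,
and by Lemma~\ref{l-crush} its result embeds again.

A move of type (i) removes at least one tetrahedron and creates no boundary tori.
A move of type (ii) removes at least $|I|\geq1$ boundary tori and adds at most
$7+|I|$ tetrahedra. It follows that every triangulation in the sequence has at
most $n+8k$ tetrahedra, and that there are at most $n+9k$ moves. Each move is
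described by $\poly(n)$ bits. At the end we have $O(n)$ tetrahedra, and after
coning every component is a 3-sphere.

The problem therefore lies in NP. It is NP-hard by \cite{dmrst}.
\end{proof}

\section{Higher Genus Boundary} \label{s-higher}

We do not know whether embeddability lies in NP when the boundary has components
of higher genus. Theorem~\ref{t-main} does reduce this question to an existence
statement, in which the Dehn filling coefficients play no part.

Suppose that $X\subset S^3$ has handlebody complement. By drilling a link from
these handlebodies, we obtain a link exterior that contains $X$. Now suppose that
the embedding and the link could always be chosen so that this exterior has a
triangulation of polynomial size, containing a subdivision of the given
triangulation of $X$ as a subcomplex. We could then guess this triangulation and
certify it using Algorithm~\ref{a-verify}.

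Our method does not supply such a bound. In Section~\ref{s-short} we rely on the
fact that a single compressing disc determines a solid torus, which is what
allows us to split the problem at an edge of a block tree. In higher genus a
compressing disc can run through several pieces of the characteristic
decomposition, and we have no comparable way to split the problem.

\begin{thebibliography}{99}
\small

\bibitem{aht} I.~Agol, J.~Hass and W.~Thurston, \emph{The computational
complexity of knot genus and spanning area}, Trans. Amer. Math. Soc.
\textbf{358} (2006), 3821--3850.

\bibitem{agol-liu} I.~Agol and Y.~Liu, \emph{Presentation length and Simon's
conjecture}, J. Amer. Math. Soc. \textbf{25} (2012), 151--187.

\bibitem{ast} I.~Agol, P.~A. Storm and W.~P. Thurston, \emph{Lower bounds on
volumes of hyperbolic Haken 3-manifolds}, with an appendix by N.~Dunfield,
J. Amer. Math. Soc. \textbf{20} (2007), 1053--1077.

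\bibitem{bds} D.~Bachman, R.~Derby-Talbot and E.~Sedgwick, \emph{Almost normal
surfaces with boundary}, Geometry and Topology Down Under, Contemp. Math. 597,
Amer. Math. Soc., 2013; arXiv:1203.4632.

\bibitem{baldwin-sivek} J.~A. Baldwin and S.~Sivek, \emph{3-manifold decision
problems and Riemann hypotheses}, arXiv:2611.06705, 2026.

\bibitem{bar-hanke} C.~B\"ar and B.~Hanke, \emph{Boundary conditions for scalar
curvature}, Perspectives in Scalar Curvature, vol.~2, World Scientific, 2023.

\bibitem{bleiler-hodgson} S.~A. Bleiler and C.~D. Hodgson, \emph{Spherical space
forms and Dehn filling}, Topology \textbf{35} (1996), 809--833.

\bibitem{bowditch} B.~H. Bowditch, \emph{Bilipschitz triangulations of Riemannian
manifolds}, preprint, 2020.

\bibitem{burton-qo} B.~A. Burton, \emph{Quadrilateral-octagon coordinates for
almost normal surfaces}, Experiment. Math. \textbf{19} (2010), 285--315.

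\bibitem{burton-crush} B.~A. Burton, \emph{A new approach to crushing 3-manifold
triangulations}, Discrete Comput. Geom. \textbf{52} (2014), 116--139.

\bibitem{dmrst} A.~de Mesmay, Y.~Rieck, E.~Sedgwick and M.~Tancer,
\emph{Embeddability in $\R^3$ is NP-hard}, J. ACM \textbf{67} (2020), no.~4.

\bibitem{fox} R.~H. Fox, \emph{On the imbedding of polyhedra in 3-space}, Ann. of
Math. \textbf{49} (1948), 462--470.

\bibitem{fkp} D.~Futer, E.~Kalfagianni and J.~S. Purcell, \emph{Dehn filling,
volume, and the Jones polynomial}, J. Differential Geom. \textbf{78} (2008),
429--464.

\bibitem{hlp} J.~Hass, J.~C. Lagarias and N.~Pippenger, \emph{The computational
complexity of knot and link problems}, J. ACM \textbf{46} (1999), 185--211.

\bibitem{ivanov} S.~V. Ivanov, \emph{The computational complexity of basic
decision problems in 3-dimensional topology}, Geom. Dedicata \textbf{131} (2008),
1--26.

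\bibitem{jackson} A.~Jackson, \emph{Recognition of Seifert fibered spaces with
boundary is in NP}, arXiv:2306.04612, 2023.

\bibitem{jr} W.~Jaco and J.~H. Rubinstein, \emph{0-efficient triangulations of
3-manifolds}, J. Differential Geom. \textbf{65} (2003), 61--168.

\bibitem{jaco-sedgwick} W.~Jaco and E.~Sedgwick, \emph{Decision problems in the
space of Dehn fillings}, Topology \textbf{42} (2003), 845--906.

\bibitem{kleiner-lott} B.~Kleiner and J.~Lott, \emph{Notes on Perelman's papers},
Geom. Topol. \textbf{12} (2008), 2587--2855.

\bibitem{kojima} S.~Kojima, \emph{Isometry transformations of hyperbolic
3-manifolds}, Topology Appl. \textbf{29} (1988), 297--307.

\bibitem{lackenby} M.~Lackenby, \emph{The efficient certification of knottedness
and Thurston norm}, Adv. Math. \textbf{387} (2021), 107796.

\bibitem{li} T.~Li, \emph{Thin position and planar surfaces for graphs in the
3-sphere}, Proc. Amer. Math. Soc. \textbf{138} (2010), 333--340.

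\bibitem{mstw} J.~Matou\v{s}ek, E.~Sedgwick, M.~Tancer and U.~Wagner,
\emph{Embeddability in the 3-sphere is decidable}, J. ACM \textbf{65} (2018),
no.~1.

\bibitem{meyerhoff} R.~Meyerhoff, \emph{A lower bound for the volume of
hyperbolic 3-manifolds}, Canad. J. Math. \textbf{39} (1987), 1038--1056.

\bibitem{mijatovic} A.~Mijatovi\'c, \emph{Simplicial structures of knot
complements}, Math. Res. Lett. \textbf{12} (2005), 843--856.

\bibitem{rieck-yamashita} Y.~Rieck and Y.~Yamashita, \emph{Cosmetic surgery and
the link volume of hyperbolic 3-manifolds}, Algebr. Geom. Topol. \textbf{16}
(2016), 3445--3521.

\bibitem{rubinstein} J.~H. Rubinstein, \emph{An algorithm to recognize the
3-sphere}, Proceedings of the International Congress of Mathematicians
(Z\"urich, 1994), Birkh\"auser, 1995, 601--611.

\bibitem{schleimer} S.~Schleimer, \emph{Sphere recognition lies in NP},
Low-dimensional and Symplectic Topology, Proc. Sympos. Pure Math. 82, Amer. Math.
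Soc., 2011, 183--213.

\bibitem{schrijver} A.~Schrijver, \emph{Theory of Linear and Integer
Programming}, Wiley, 1986.

\bibitem{thompson94} A.~Thompson, \emph{Thin position and the recognition problem
for $S^3$}, Math. Res. Lett. \textbf{1} (1994), 613--630.

\bibitem{thompson97} A.~Thompson, \emph{Thin position and bridge number for knots
in the 3-sphere}, Topology \textbf{36} (1997), 505--507.

\bibitem{thurston} W.~P. Thurston, \emph{The Geometry and Topology of
Three-Manifolds}, lecture notes, Princeton University, 1978--1980.

\bibitem{white} M.~E. White, \emph{A diameter bound for closed, hyperbolic
3-manifolds}, arXiv:math/0104192, 2001.

\bibitem{zentner} R.~Zentner, \emph{Integer homology 3-spheres admit irreducible
representations in $SL(2,\mathbb{C})$}, Duke Math. J. \textbf{167} (2018),
1643--1712.

\end{thebibliography}

\end{document}
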